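\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Dynamical degrees of machines]{Dynamical degrees of machines: a birational map with no point of maximal arithmetic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37P15; Secondary 14E07, 37P30, 03D35}
\maketitle
\setcounter{tocdepth}{1}
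\tableofcontents

\begin{abstract}
We attach a birational map of projective space to every machine that evaluates polynomials and tests for zero. The logarithmic sizes of its iterates satisfy a linear recursion whose coefficients record the outcomes of the tests, and the dynamical degree is the Perron root of this recursion.

In this way we construct a birational map over $\Q$ for which every algebraic point has arithmetic degree strictly smaller than the dynamical degree. This answers a question of Matsuzawa and Xie. We also show that the dynamical degree in a family can drop along any recursively enumerable union of hypersurfaces, and that it is undecidable whether a dynamical degree is algebraic, or whether two dynamical degrees are equal.
\end{abstract}

\section{Introduction}

Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of a projective variety over $\Qbar$. Its \emph{dynamical degree} $\lambda_1(f)$ is the exponential growth rate of the degrees of the iterates $f^n$. Let $X_f(\Qbar)$ be the set of algebraic points whose forward orbit avoids the indeterminacy locus, and let $h\ge1$ be a logarithmic Weil height for an ample divisor. The \emph{upper arithmetic degree} of $\xi\in X_f(\Qbar)$ is
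\[
\overline\alpha_f(\xi)=\limsup_{n\to\infty}h(f^n(\xi))^{1/n}.
\]
When the limit exists, it is called the \emph{arithmetic degree} $\alpha_f(\xi)$.

One always has $\overline\alpha_f(\xi)\le\lambda_1(f)$. Matsuzawa and Xie proved that for every $\varepsilon>0$ there are points with $\alpha_f(\xi)\ge\lambda_1(f)-\varepsilon$ \cite[Theorem 1.2]{MX}. At the end of \cite[\S3]{MX} they ask whether $\varepsilon$ can be removed. Is there always an algebraic point with $\alpha_f(\xi)=\lambda_1(f)$? They observe that the answer would be negative if there were a family of maps whose dynamical degree drops at \emph{every} algebraic parameter, and they leave the existence of such a family open.

In this paper, we construct such a family. The construction also answers two related questions. How complicated can the locus be on which the dynamical degree drops? Which properties of a dynamical degree can be decided from the formula for the map?

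\begin{theorem}\label{thm main}\leavevmode
\begin{itemize}
\item[{\rm(a)}] There is a birational self-map $F$ of $X=\PP^1\times\PP^{15}$, defined over $\Q$, such that
\[
\overline\alpha_F(\xi)<\lambda_1(F)\qquad\text{for every }\xi\in X_F(\Qbar).
\]
\item[{\rm(b)}] Let $\calQ$ be a recursively enumerable set of nonzero polynomials in $\Z[Y_1,\dots,Y_g]$. There are a real number $\lambda$ and a family $(f_y)_{y\in\mathbb{A}^g}$ of birational self-maps of a projective space, defined over $\Q$, with the following property. For $y\in\C^g$, we have $\lambda_1(f_y)<\lambda$ if $Q(y)=0$ for some $Q\in\calQ$, and $\lambda_1(f_y)=\lambda$ otherwise.
\item[{\rm(c)}] No algorithm decides whether the dynamical degree of a given birational self-map of $\PP^{13}$ over $\Q$ is an algebraic number. No algorithm decides whether two such maps have the same dynamical degree.
\end{itemize}
\end{theorem}

Our approach resembles an idea of Lee, Li, Mills, Schiffler and Seceleanu \cite[\S4]{LLMSS}. For the nonlinear frieze recursion of a wild quiver, they show that the logarithms of the coordinates satisfy a linear recursion up to a negligible error. The growth is therefore governed by a Perron root, and their theorem follows from an arithmetic property of that root. We take logarithms at all places of a function field, and we design the nonlinear map so that the linear recursion is one that we prescribe. The key result is Proposition \ref{prop key}. It turns any machine into a birational map whose dynamical degree is the Perron root of a linear recursion of infinite order. The $k$-th coefficient of the recursion counts the tested registers that are nonzero at time $k$.

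For part (a), we use a machine that evaluates every integer polynomial at its input $y$. If $y$ is algebraic, then one of these values vanishes, so one coefficient becomes smaller and so does the Perron root. Part (b) is proved in the same way.

For part (c), we slow down an arbitrary program so that the coefficients change very rarely. If the program runs forever, Liouville's inequality shows that the Perron root is transcendental.

Points of maximal arithmetic degree are known to exist for surjective morphisms \cite[Theorem 1.6]{MSS}, \cite{SS} and for several classes of rational maps \cite{KS14,MW}. Dynamical degrees in families were studied by Silverman and Call \cite{SC}. Xie proved that they are lower semicontinuous and can be computed to any given precision \cite{X24}; parts (b) and (c) show the limits of these two theorems. He also found a plane birational map whose dynamical degree drops modulo every prime \cite{X15}, which is the closest precursor of (a). There the drop is possible because every nonzero element of a finite field is a root of unity, and no such reason is available over $\Qbar$.

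Transcendental dynamical degrees were first found by Bell, Diller and Jonsson \cite{BDJ}, and for birational maps by the same authors with Krieger \cite{BDJK}. An equation of the shape \eqref{eq perron} is central to their work, with coefficients given by the degrees of the iterates of a monomial map. Computing degrees by counting zeros and poles along singularity patterns is a method of Halburd \cite{H}. Our machines are a version of those of Blum, Shub and Smale \cite{BSS}, and the use of infinitesimals to imitate exact operations is familiar from algebraic complexity theory. To our knowledge, it is new that the coefficients in \eqref{eq perron} can be produced by an arbitrary computation.

Section \ref{sect 2} collects the facts on degrees, places, recursions and machines that we use. The key result is proved in Section \ref{sect map}. Parts (a) and (b) of Theorem \ref{thm main} are proved in Section \ref{sect families}, and part (c) in Section \ref{sect decide}. Section \ref{sect examples} contains examples.

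\section{Preliminaries}\label{sect 2}

All fields have characteristic zero.

\subsection{Degrees and heights}
Let $f$ be a dominant rational self-map of $\PP^N$ over a field $K$. In affine coordinates, write $f=(A_1/A_0,\dots,A_N/A_0)$, where the polynomials $A_0,\dots,A_N$ have no common factor. Then $\deg f=\max_i\deg A_i$, and
\[
\lambda_1(f)=\lim_{n\to\infty}(\deg f^n)^{1/n}\le\deg f.
\]
This number does not change when $K$ is extended. The dynamical degree is defined on any projective variety and is invariant under birational conjugation \cite{DS,Tr}. For $K=\Qbar$ and every algebraic point $\xi$ whose orbit is well defined, we have
\begin{equation}\label{eq upper}
\overline\alpha_f(\xi)\le\lambda_1(f);
\end{equation}
see \cite[Theorem 1.4]{Ma}.

\subsection{Logarithms at the places of a function field}\label{sect places}
Let $\calF$ be the field of rational functions over $K$ in $N$ variables. Give each variable a positive integer weight, and let $\wt(A)$ be the weighted degree of a polynomial $A$. By a \emph{place} we mean one of the following functions on $\calF^*$:
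\[
L_\infty(A/B)=\wt(A)-\wt(B),\qquad L_G(\varphi)=-\wt(G)\ord_G(\varphi),
\]
where $G$ runs over the irreducible polynomials up to scalars. We set $L(0)=-\infty$.

Each place $L$ is the logarithm of a non-archimedean absolute value that is trivial on $K$. Thus $L(\varphi\psi)=L(\varphi)+L(\psi)$ and $L(\varphi+\psi)\le\max(L(\varphi),L(\psi))$, with equality if $L(\varphi)\ne L(\psi)$. Unique factorization gives the product formula
\begin{equation}\label{eq product}
\sum_L L(\varphi)=0\qquad(\varphi\in\calF^*).
\end{equation}
If $A_0\neq0$ and $A_0,\dots,A_N$ have no common factor, then $\max_iL_G(A_i)=0$ for every $G$. Together with \eqref{eq product} for $A_0$, this yields
\begin{equation}\label{eq height}
\sum_L\max\bigl(0,L(A_1/A_0),\dots,L(A_N/A_0)\bigr)=\max_i\wt(A_i).
\end{equation}

\subsection{Linear recursions of infinite order}
Let $M$ be a positive integer and let $\gamma=(\gamma_k)_{k\ge0}$ be a bounded sequence of positive integers. Consider the equation
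\begin{equation}\label{eq perron}
M\sum_{k\ge0}\gamma_k\lambda^{-k-1}=1.
\end{equation}
Its left side decreases strictly from $\infty$ to $0$ on the interval $(1,\infty)$. So there is exactly one solution $\lambda>1$, and it satisfies $\lambda>M$. We call it the \emph{Perron root} of $(M,\gamma)$.

\begin{lemma}\label{lem perron}
Let $\lambda$ be the Perron root of $(M,\gamma)$.
\begin{itemize}
\item[{\rm(1)}] If $1\le\gamma'_k\le\gamma_k$ for all $k$ and $\gamma'\ne\gamma$, then the Perron root of $(M,\gamma')$ is smaller than $\lambda$.
\item[{\rm(2)}] If $e_0>0$ and $e_{n+1}=M\sum_{k=0}^n\gamma_ke_{n-k}$ for all $n\ge0$, then $(e_0+\dots+e_n)^{1/n}$ tends to $\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) holds because $M\sum\gamma'_k\lambda^{-k-1}<1$.

For (2), induction and \eqref{eq perron} give $e_n\le e_0\lambda^n$. Now let $1<\mu<\lambda$. Choose $n_0$ with $M\sum_{k\le n_0}\gamma_k\mu^{-k-1}\ge1$, and then $C>0$ with $e_n\ge C\mu^n$ for $n\le n_0$. By induction, $e_n\ge C\mu^n$ for all $n$.
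\end{proof}

\subsection{Machines}\label{sect machines}
A \emph{machine} over $K$ consists of integers $0\le t\le r$, a polynomial map $P\colon K^r\times K^t\to K^r$, and an initial state $c(0)\in K^r$. The $r$ coordinates of a state are its \emph{registers}, and the first $t$ registers are \emph{tested}. For $c\in K^r$, let $\chi(c)\in\{0,1\}^t$ have $i$-th entry $1$ if $c_i=0$, and $0$ otherwise. The \emph{run} of the machine is the sequence
\[
c(k+1)=P\bigl(c(k),\chi(c(k))\bigr)\qquad(k\ge0).
\]
We write $\nu_k$ for the number of tested registers of $c(k)$ that are nonzero. The \emph{degree} of the machine is the total degree of $P$.

We describe machines by mutually exclusive rules of the form ``if these tested registers are zero and those are not, then make this polynomial substitution''. All assignments in a rule are simultaneous, and registers that are not mentioned keep their value. To obtain $P$, multiply each substitution by the indicator of its condition, written as a polynomial in $\chi_1,\dots,\chi_t$ of degree at most $t$, and add the results.

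A \emph{counter program} is a list of instructions numbered $1,\dots,J$ that act on finitely many counters with values in $\Z_{\ge0}$. An instruction increases a counter and jumps; or it tests a counter, decreases it if it is nonzero, and jumps according to the outcome; or it prints a letter from a finite alphabet and jumps; or it is the halting instruction, which changes nothing. The program starts at instruction $1$ with all counters zero. We use two classical facts \cite[Chapters 11 and 14]{Mi}. Counter programs simulate Turing machines, and it is undecidable whether a program with two counters reaches its halting instruction.

Every counter program defines a machine over $\Q$. The counters are the tested registers, and one further register $s$ holds the number of the current instruction. Let $\ell_1,\dots,\ell_J\in\Q[s]$ be the Lagrange polynomials, so that $\ell_j(j)=1$ and $\ell_j(i)=0$ for the other $i\in\{1,\dots,J\}$. One step of the program is the sum over $j$ of $\ell_j(s)$ times the result of instruction $j$.

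\section{The birational map of a machine}\label{sect map}

Throughout this section, we fix a machine over $K$ of degree $d$, a constant $\theta\in K$ and an integer $M\ge7\max(d,3)$. The constant $\theta$ does not affect the dynamical degree. It will be used only to control the fibre at infinity in part (a).

\subsection{The construction}
Let $N=2r+3$. On $\mathbb{A}^N$ we use the coordinates $z,w,x$, $u=(u_1,\dots,u_r)$ and $v=(v_1,\dots,v_r)$. Define
\begin{align*}
E&=w^6+z^3+\theta,\\
\bar u_i&=\bigl(w^6u_i+z^3c_i(0)\bigr)/E&&(1\le i\le r),\\
T_i&=E^2(1+z^2\bar u_i^2),\qquad \delta_i=E^2/T_i&&(1\le i\le t),\\
D&=z\,E\,T_1\cdots T_t.
\end{align*}
Note that $E$, $T_i$ and $D$ are nonzero polynomials in $z,w,u$. The \emph{map of the machine} is
\begin{equation}\label{eq map}
f(z,w,x,u,v)=\Bigl(z+\frac xz+\frac1{D^M},\ \ z,\ \ w,\ \ P(\bar u,\delta)+\frac v{z^3},\ \ u\Bigr).
\end{equation}
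It is birational. Indeed, $z,w,u$ are among the coordinates of the image. They determine $D$, $\bar u$ and $\delta$, and then one can solve for $x$ and $v$.

The formula is meant to work as follows. A zero of $D$ creates a pole of $z$, and this pole persists. At the pole, $\bar u$ first equals the initial state and afterwards equals $u$, up to a small error, and the $\delta_i$ perform the tests. So a new copy of the machine starts at every zero of $D$. The running copies give poles to $D$, and these force $D$ to have new zeros.

Set
\begin{equation}\label{eq gamma}
\gamma_0=6t+4+2\nu_0,\qquad\gamma_k=12t+7+2\nu_k\quad(k\ge1).
\end{equation}

\begin{proposition}\label{prop key}
The dynamical degree $\lambda_1(f)$ is the Perron root of $(M,\gamma)$.
\end{proposition}

\subsection{The dynamics at one place}
Let $\calF=K(z,w,x,u,v)$. Give $z$ weight $7$ and every other variable weight $1$. Fix a place $L$, and let $\xi\in\calF^N$ be a point. Until the end of this subsection, $z,w,x,u_i,v_i$ denote the coordinates of $\xi$, and $E,\bar u_i,T_i,\delta_i,D$ are evaluated at $\xi$.

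We call $\xi$ \emph{integral} if $L\le0$ on all its coordinates. Let $e>0$. We say that $\xi$ has \emph{age $0$ and size $e$} if, for all $i$,
\[
L(z)=e,\qquad L(w),\,L(u_i)\le e/7,\qquad L(x),\,L(v_i)\le e.
\]
For $k\ge1$, we say that $\xi$ has \emph{age $k$ and size $e$} if, for all $i$,
\[
L(z)=L(w)=e,\qquad L\bigl(u_i-c_i(k)\bigr)\le-2e,\qquad L(x),\,L(v_i)\le e.
\]
In both cases, the largest value of $L$ on the coordinates of $\xi$ is $e$.

\begin{lemma}\label{lem integral}
Suppose that $\xi$ is integral and $D\ne0$, and put $\kappa=-L(D)$. Then $\kappa\ge0$. If $\kappa=0$, then $f(\xi)$ is integral. If $\kappa>0$, then $f(\xi)$ has age $0$ and size $M\kappa$.
\end{lemma}

\begin{proof}
The factors $z,E,T_1,\dots,T_t$ of $D$ are polynomials in the coordinates, so $L\le0$ on each of them. Hence $\kappa\ge0$, and $L\ge-\kappa$ on each factor. Therefore
\[
L(x/z),\ L(\bar u_i),\ L(\delta_i)\le\kappa,\qquad L(v_i/z^3)\le3\kappa.
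\]
On the coordinates of $P(\bar u,\delta)+v/z^3$ we thus have $L\le\max(d,3)\kappa\le M\kappa/7$. Moreover, $L(D^{-M})=M\kappa$. If $\kappa=0$, these bounds show that $f(\xi)$ is integral. If $\kappa>0$, then $D^{-M}$ dominates the first coordinate of $f(\xi)$, and the conditions for age $0$ and size $M\kappa$ hold.
\end{proof}

\begin{lemma}\label{lem age}
Suppose that $\xi$ has age $k\ge0$ and size $e$. Then $L(D)=\gamma_ke$, and $f(\xi)$ has age $k+1$ and size $e$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq ubar}
L\bigl(\bar u_i-c_i(k)\bigr)\le-2e\qquad(1\le i\le r).
\end{equation}
If $k=0$, then $L(E)=3e$ and
\[
\bar u_i-c_i(0)=\bigl(w^6u_i-(w^6+\theta)c_i(0)\bigr)/E.
\]
The numerator has $L\le e$, which gives \eqref{eq ubar}. If $k\ge1$, then $L(E)=6e$, $L(u_i)\le0$ and
\[
\bar u_i-u_i=\bigl(z^3c_i(0)-(z^3+\theta)u_i\bigr)/E.
\]
So $L(\bar u_i-u_i)\le-3e$, and \eqref{eq ubar} follows from the assumption on $u_i$.

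Now let $i\le t$, and recall that $\delta_i=(1+z^2\bar u_i^2)^{-1}$. If $c_i(k)\ne0$, then $L(\bar u_i)=0$ by \eqref{eq ubar}. In this case
\[
L(1+z^2\bar u_i^2)=2e,\qquad L(\delta_i)=-2e.
\]
If $c_i(k)=0$, then $L(z^2\bar u_i^2)\le-2e$ by \eqref{eq ubar}. In this case
\[
L(1+z^2\bar u_i^2)=0,\qquad L(\delta_i-1)\le-2e.
\]
Adding the contributions of the factors of $D$, we obtain
\[
L(D)=e+(2t+1)L(E)+2e\nu_k=\gamma_ke.
\]

We have also shown that $(\bar u,\delta)$ is congruent to $(c(k),\chi(c(k)))$ modulo the ideal $\{L\le-2e\}$ of the ring $\{L\le0\}$. Since $P$ has coefficients in $K$, it follows that $P(\bar u,\delta)$ is congruent to $c(k+1)$. The elements $v_i/z^3$ lie in the same ideal. So the $u$-coordinates of $f(\xi)$ satisfy the condition for age $k+1$.

Finally, $L(x/z)\le0$ and $L(D^{-M})<0$, so the first coordinate of $f(\xi)$ has $L=e$. The remaining coordinates are $z$, $w$ and the $u_i$. They satisfy $L(z)=e$ and $L(w),L(u_i)\le e$, as required.
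\end{proof}

\subsection{The linear recursion}
We now sum over all places.

\begin{proof}[Proof of Proposition \ref{prop key}]
Let $\xi_n\in\calF^N$ be the tuple of coordinate functions of $f^n$. Its entries are algebraically independent because $f$ is birational, so $D(\xi_n)\ne0$.

The point $\xi_0$ is the tuple of variables. It is integral at every place $L_G$, and it has age $0$ and size $7$ at $L_\infty$. Say that a place is \emph{born at time $n$} if $n$ is the first index for which $\xi_n$ is not integral there. By Lemmas \ref{lem integral} and \ref{lem age}, for such a place there is a number $e>0$ such that $\xi_{n+k}$ has age $k$ and size $e$ for all $k\ge0$. We call $e$ the size of the place.

Let $e_n$ be the sum of the sizes of the places born at time $n$. The sum is finite, since $L$ is positive on the first coordinate of $\xi_n$ at each of these places. We have $e_0=7$. Using Lemma \ref{lem integral}, then \eqref{eq product}, and then Lemma \ref{lem age}, we get
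\begin{align*}
e_{n+1}&=-M\sum_{\xi_n\text{ integral at }L}L(D(\xi_n))\\
&=M\sum_{\xi_n\text{ not integral at }L}L(D(\xi_n))\ =\ M\sum_{k=0}^n\gamma_ke_{n-k}.
\end{align*}

For the point $\xi_n$, the left side of \eqref{eq height} equals $e_0+\dots+e_n$. All weights lie between $1$ and $7$, so
\[
\deg f^n\le e_0+\dots+e_n\le7\deg f^n.
\]
The result now follows from Lemma \ref{lem perron}(2).
\end{proof}

\section{Proof of the main theorem parts (a) and (b), families}\label{sect families}

\subsection{A machine that evaluates all polynomials}\label{sect all}
The machine has six registers $(a,m,q,s,j,y)$, of which the first four are tested. Its initial state is $(0,0,0,0,0,y)$, where $y\in K$ is the input. Let $\ell_0,\ell_1,\ell_2\in\Q[s]$ be the quadratic Lagrange polynomials for the nodes $0,1,2$. The rules are the following.
\begin{itemize}
\item[(R1)] If $m\ne0$, then
\[
m\gets m-1,\qquad q\gets q+\ell_2(s),\qquad s\gets s+1-3\ell_2(s).
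\]
\item[(R2)] If $m=0$ and $(q,s)\ne(0,0)$, then $m\gets q$, $q\gets0$, $s\gets0$ and
\[
a\gets\ell_0(s)\,ya+\ell_1(s)(a+1)+\ell_2(s)(a-1).
\]
\item[(R3)] If $m=q=s=0$, then $j\gets j+1$, $m\gets j+1$ and $a\gets0$.
\end{itemize}
The polynomial map $P$ has rational coefficients and degree at most $8$, and it does not depend on the input.

\begin{lemma}\label{lem all}
At each time $k$, the registers $m,q,s$ do not depend on the input $y$, and the register $a$ equals $A_k(y)$ for a polynomial $A_k\in\Z[Y]$ that does not depend on $y$. Every polynomial in $\Z[Y]$ is equal to some $A_k$.
\end{lemma}

\begin{proof}
The registers $a$ and $y$ influence neither the choice of the rule nor the values of $m,q,s,j$, and $s$ always lies in $\{0,1,2\}$. This proves the first statement.

Starting from $q=s=0$, repeated use of (R1) divides $m$ by $3$, with quotient $q$ and remainder $s$. Then (R2) replaces $a$ by $ya$, $a+1$ or $a-1$, according as the remainder is $0$, $1$ or $2$, and the division starts again with the quotient. When the quotient is zero, (R3) passes to the next value of $j$. Thus for each $j\ge1$ the machine starts from $a=0$ and applies the operations given by the ternary digits of $j$, beginning with the least significant one.

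Every finite word in the three operations is an initial segment of such a sequence. By Horner's scheme, every integer polynomial is obtained from $0$ by one of these words.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}(a)}
Let $f_y$ be the map \eqref{eq map} of this machine, with $M=56$ and $\theta=y^2$. Here $N=15$. Regarding $y$ as the coordinate on $\PP^1$, we obtain a birational map
\[
F\colon\PP^1\times\PP^{15}\dashrightarrow\PP^1\times\PP^{15},\qquad F(y,\xi)=(y,f_y(\xi)),
\]
which is defined over $\Q$. The polynomial $D$ does not vanish identically for any finite value of $y$. Hence $F$ restricts to $f_y$ on the fibre over each $y\in\Qbar$.

Let $\lambda$ be the dynamical degree of the generic fibre, that is, of the map obtained for $K=\Q(Y)$ and input $Y$. The degree of an iterate of $F$, viewed as a map of $\PP^{16}$, is at least its degree in the $15$ fibre variables. By birational invariance, we conclude that
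\begin{equation}\label{eq generic}
\lambda_1(F)\ge\lambda>56.
\end{equation}

We claim that every fibre over a point of $\PP^1(\Qbar)$ has dynamical degree smaller than $\lambda$. First let $y\in\Qbar$. By Lemma \ref{lem all}, the number $\nu_k$ for the input $y$ is at most the number $\nu_k$ for the input $Y$, for every $k$. The inequality is strict when $A_k$ is a nonzero polynomial that vanishes at $y$, and such a $k$ exists. Proposition \ref{prop key} and Lemma \ref{lem perron}(1) now give $\lambda_1(f_y)<\lambda$.

Next consider the fibre over $\infty$. The polynomial $E$ has degree $2$ in $y$, while the numerators of the $\bar u_i$ have degree at most $1$ in $y$. So the functions $\bar u_i$, $\delta_i$ and $1/D$ restrict to $0$, $1$ and $0$ on this fibre. Therefore $F$ restricts to
\[
f_\infty(z,w,x,u,v)=\bigl(z+x/z,\ z,\ w,\ p+v/z^3,\ u\bigr),
\]
where $p\in\Q^6$ is a constant vector. This is a birational map of degree $4$, so $\lambda_1(f_\infty)\le4<\lambda$. The claim is proved.

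Finally, let $(y,\xi)\in X_F(\Qbar)$. The map $F$ is regular at each point of the orbit of $(y,\xi)$, and hence so is its restriction $f_y$ to the fibre. The first coordinate is constant along the orbit. Thus \eqref{eq upper} and \eqref{eq generic} give
\[
\overline\alpha_F(y,\xi)=\overline\alpha_{f_y}(\xi)\le\lambda_1(f_y)<\lambda\le\lambda_1(F).
\]
This completes the proof. \qed

\begin{remark}
By \cite[Theorem 1.2]{MX}, the arithmetic degrees of $F$ have supremum $\lambda_1(F)$. We have shown that the supremum is not attained. Products with an identity map give examples in every dimension $\ge16$; we have not tried to minimize the dimension.

The function $y$ is invariant, so $F$ has no Zariski dense orbit. The example is therefore compatible with the Kawaguchi--Silverman conjecture \cite{KS16}, which predicts $\alpha_f(\xi)=\lambda_1(f)$ for points with a dense orbit.
\end{remark}

\subsection{Proof of Theorem \ref{thm main}(b)}
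We add three registers $a,b,o$ to the machine of a counter program, with initial values $1,0,1$. Among these, only $o$ is tested. The program prints letters from the alphabet $\{Y_1,\dots,Y_g,+,-,*\}$, and printing a letter has the following effect:
\[
\begin{array}{ll}
Y_i:\quad a\gets y_ia;&\qquad +:\quad b\gets b+a,\ \ a\gets1;\\[2pt]
*:\quad\ o\gets b,\ \ b\gets0;&\qquad -:\quad b\gets b-a,\ \ a\gets1.
\end{array}
\]
Here $y_1,\dots,y_g$ are coefficients of $P$. Every integer polynomial $Q$ is a sum of monomials with signs, so one can compute a word ending in $*$ that puts $Q(y)$ into the register $o$ and restores $a=1$, $b=0$.

Since $\calQ$ is recursively enumerable, there is a counter program that prints such words for exactly the polynomials in $\calQ$, one after another. At time $k$, the register $o$ then holds $O_k(y)$, where $O_k\in\calQ\cup\{1\}$ does not depend on $y$, and every element of $\calQ$ occurs among the $O_k$. The counters do not depend on $y$ either.

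Choose $M$ large enough for all $y$, let $\theta=0$, and let $f_y$ be the map \eqref{eq map}. Let $\lambda$ be the Perron root obtained by counting $o$ as nonzero at all times. If no element of $\calQ$ vanishes at $y$, then $\lambda_1(f_y)=\lambda$ by Proposition \ref{prop key}. Otherwise some of the $\nu_k$ decrease by one and the others are unchanged, so $\lambda_1(f_y)<\lambda$ by Lemma \ref{lem perron}(1). \qed

\section{Proof of the main theorem part (c), undecidability}\label{sect decide}

We first study the arithmetic nature of the Perron root, and then apply the result to counter programs.

\subsection{Algebraic and transcendental Perron roots}
Put $b_0=\gamma_0$ and $b_k=\gamma_k-\gamma_{k-1}$ for $k\ge1$. Multiplying \eqref{eq perron} by $\lambda-1$, we obtain
\begin{equation}\label{eq b}
\lambda-1=M\sum_{k\ge0}b_k\lambda^{-k}.
\end{equation}

\begin{lemma}\label{lem liouville}
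Let $M\ge21$, and let $\lambda$ be the Perron root of $(M,\gamma)$.
\begin{itemize}
\item[{\rm(1)}] If $\gamma$ is eventually constant, then $\lambda$ is algebraic.
\item[{\rm(2)}] Let $0=k_0<k_1<\cdots$ be integers with $k_{j+1}/k_j\to\infty$. Suppose that $b_k=0$ unless $k$ is of the form $k_j$ or $k_j+1$, that $b_{k_j}=-2$ for $j\ge1$, and that $|b_k|\le6$ for $k\ge2$. Then $\lambda$ is transcendental.
\end{itemize}
\end{lemma}

\begin{proof}
In case (1), the sum in \eqref{eq b} is finite.

In case (2), let $j$ be large and consider the integer polynomial
\[
R_j(Z)=Z^{k_j+1}\Bigl(Z-1-M\sum_{k\le k_j+1}b_kZ^{-k}\Bigr).
\]
It has degree $k_j+2$, and its coefficients are bounded independently of $j$. By \eqref{eq b},
\[
R_j(\lambda)=M\lambda^{k_j+1-k_{j+1}}\Bigl(-2+\sum_{i\ge1}b_{k_{j+1}+i}\,\lambda^{-i}\Bigr).
\]
The last sum has absolute value at most $6/(\lambda-1)<1$. Hence
\[
0<|R_j(\lambda)|\le3M\lambda^{k_j+1-k_{j+1}}.
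\]
If $\lambda$ were algebraic, Liouville's inequality \cite[\S1.5]{BG} would give a constant $C>1$ with $|R_j(\lambda)|\ge C^{-k_j}$ for all large $j$. This is impossible, because $k_{j+1}/k_j\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}(c)}
Take a program with two counters $C_1,C_2$ and halting instruction $J$. We define a machine $\calM$ with five registers $(C_1,C_2,\tau,s,W)$. The first three are tested, and the initial state is $(0,0,0,1,2)$. The register $\tau$ is a timer, and there are two rules.
\begin{itemize}
\item If $\tau\ne0$, then $\tau\gets\tau-1$.
\item If $\tau=0$, then one step of the program is applied to $(C_1,C_2,s)$, and $\tau\gets W$, $W\gets W^2$.
\end{itemize}
The machine $\calM'$ is the same, except that $\tau\gets W$ is replaced by $\tau\gets(1-\ell_J(s))W$. Let $f$ and $f'$ be the maps of $\calM$ and $\calM'$, formed with $\theta=0$ and a common value of $M$. They are birational self-maps of $\PP^{13}$ over $\Q$, and they can be computed from the program.

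In the run of $\calM$, the timer vanishes exactly at the times
\begin{equation}\label{eq times}
k_0=0,\qquad k_{j+1}=k_j+1+2^{2^j}.
\end{equation}
The counters can change only between the times $k_j$ and $k_j+1$. So $\nu_k$ is constant for $k_j<k<k_{j+1}$, and it decreases by one at $k=k_{j+1}$. Since $0\le\nu_k\le3$, formula \eqref{eq gamma} shows that Lemma \ref{lem liouville}(2) applies. By Proposition \ref{prop key}, the number $\lambda_1(f)$ is transcendental, whatever the program is.

If the program does not halt, then $\calM$ and $\calM'$ have the same run, and $\lambda_1(f')=\lambda_1(f)$. If it halts, then in the run of $\calM'$ the timer eventually stays at zero and the counters stop changing. In this case $\lambda_1(f')$ is algebraic by Lemma \ref{lem liouville}(1). We conclude that
\[
\text{the program halts}\iff\lambda_1(f')\text{ is algebraic}\iff\lambda_1(f')\ne\lambda_1(f).
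\]
Since the halting problem is undecidable, so are the other two conditions. \qed

\section{Examples}\label{sect examples}

\subsection{No registers}
For $r=t=0$, $\theta=0$ and $M=21$, we get the map
\[
f(z,w,x)=\Bigl(z+\frac xz+\frac1{z^{21}(w^6+z^3)^{21}},\ z,\ w\Bigr)
\]
of $\PP^3$. Here $\gamma=(4,7,7,\dots)$, and the sequence $e_n$ begins with $7$, $588$, $50421$. Equation \eqref{eq b} becomes $\lambda^2-85\lambda-63=0$, so $\lambda_1(f)\approx85.73$.

\subsection{A timer}
Keep only the registers $(\tau,W)$ of the machine $\calM$, with $\tau$ tested and initial state $(0,2)$. Then
\[
P(\tau,W,\chi)=\bigl(\chi W+(1-\chi)(\tau-1),\ \chi W^2+(1-\chi)W\bigr),
\]
and we can take $M=21$. We have $\gamma_0=10$. For $k\ge1$, we have $\gamma_k=19$ at the times \eqref{eq times} and $\gamma_k=21$ otherwise. The result is a birational map of $\PP^7$ whose dynamical degree $\lambda\approx212.089$ satisfies
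\[
\lambda=210+\frac{441}{\lambda-1}-42\bigl(\lambda^{-3}+\lambda^{-8}+\lambda^{-25}+\lambda^{-282}+\cdots\bigr).
\]
It is transcendental by Lemma \ref{lem liouville}(2).

\subsection{The fibre over $\sqrt2$}
Consider the family of Section \ref{sect all}. The ternary digits of $j=217$, starting with the least significant one, are $1,0,0,2,2$. While the machine works on this value of $j$, the register $a$ takes the values
\[
0,\quad1,\quad y,\quad y^2,\quad y^2-1,\quad y^2-2.
\]
For $y=\sqrt2$ the last value is zero. This lowers a coefficient $\gamma_k$ by $2$, and so $\lambda_1(f_{\sqrt2})<\lambda$. On the other hand, $\lambda_1(f_\pi)=\lambda$. In this family, a complex number $y$ is transcendental if and only if $\lambda_1(f_y)=\lambda$.

\end{document}
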